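\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\,\mathrm{d}}
\newcommand{\inp}[2]{\langle #1,\,#2\rangle}
\newcommand{\A}{\mathscr A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

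\title[Reflexivity of subnormal modules]{Reflexivity and hyperreflexivity of\\ subnormal Hilbert modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Olin and Thomson proved in 1980 that every subnormal operator is reflexive. For subnormal $d$-tuples with $d\ge 2$, reflexivity has been known only under additional hypotheses. We prove that every subnormal $d$-tuple is reflexive. More generally, let $\A$ be the weak$^*$ closed unital algebra generated by any jointly subnormal family on a separable Hilbert space. We show that $\A$ has property $\mathbb A_1(1)$, and that every weak$^*$ closed subspace of $\A$ is hyperreflexive with an absolute constant. The last assertion appears to be new even for a single subnormal operator. The proofs use no assumption on the spectrum and no analytic structure. They rest on an extremal problem that produces one vector whose representing measure dominates a prescribed measure.
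\end{abstract}

\maketitle
\tableofcontents

\section{Subnormal modules and their submodules}\label{S1}

In 1978, S. Brown \cite{Br} proved that subnormal operators have nontrivial invariant subspaces. Two years later, Olin and Thomson \cite{OT} showed that these subspaces determine the weakly closed algebra generated by the operator, which extended Sarason's theorem \cite{Sa} on normal and analytic Toeplitz operators. This paper treats the corresponding problem in several variables: whether the submodules of a subnormal Hilbert module determine the algebra that acts on it.

All Hilbert spaces are complex and separable. We write $\mathcal B(\cH)$ for the algebra of bounded operators on $\cH$, with its weak$^*$ topology as the dual of the trace class. The orthogonal projection onto a closed subspace $\cM$ is $P_\cM$, and $P^\perp_\cM=I-P_\cM$. The open unit disc and the unit circle are $\mathbb D$ and $\mathbb T$. Integrals and averages over $\mathbb T$, or over a product of circles, refer to normalized Haar measure. We put $\log^+t=\max\{\log t,0\}$. A \emph{probability density} is a nonnegative function with integral $1$.

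A family of operators on $\cH\ne\{0\}$ is \emph{subnormal} if it is the restriction to $\cH$ of a commuting family of normal operators that act on a Hilbert space $\cK\supseteq\cH$ and leave $\cH$ invariant. The weak$^*$ closed unital algebra generated by a subnormal family will be called a \emph{subnormal algebra}. A commuting $d$-tuple $S=(S_1,\dots,S_d)$ makes $\cH$ a Hilbert module over $\mathbb C[z_1,\dots,z_d]$, and the module is \emph{subnormal} if $S$ is. Its \emph{submodules} are the closed subspaces invariant under $S_1,\dots,S_d$. The weak$^*$ closure of $\{p(S):p\in\mathbb C[z_1,\dots,z_d]\}$ is denoted by $\A_S$.

For a linear subspace $\mathscr S$ of $\mathcal B(\cH)$ and $T\in\mathcal B(\cH)$, set
\[
\beta_{\mathscr S}(T):=\sup_{\|x\|\le1}\dist(Tx,\mathscr Sx).
\]
This is a seminorm in $T$, and $\beta_{\mathscr S}(T)\le\dist(T,\mathscr S)$. If $\mathscr S$ is a unital algebra, then $\beta_{\mathscr S}(T)$ is the supremum of $\|P_\cM^\perp TP_\cM\|$ over the closed $\mathscr S$-invariant subspaces $\cM$. One calls $\mathscr S$ \emph{reflexive} if $\beta_{\mathscr S}(T)=0$ implies $T\in\mathscr S$, and \emph{hyperreflexive} if there is a constant $C$ such that
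\[
\dist(T,\mathscr S)\le C\beta_{\mathscr S}(T),\qquad T\in\mathcal B(\cH).
\]
A tuple is reflexive if the weakly closed unital algebra it generates is reflexive.

For a weak$^*$ closed unital algebra $\A\subseteq\mathcal B(\cH)$, let $\A_*$ be the space of weak$^*$ continuous functionals on $\A$. For $x,y\in\cH$, we write $[x]:=\overline{\A x}$ and define $x\otimes y\in\A_*$ by $(x\otimes y)(f)=\inp{fx}{y}$. The algebra has \emph{property $\mathbb A_1(1)$} if, for every $L\in\A_*$ and $\eps>0$, one can write $L=x\otimes y$ with $\|x\|\|y\|\le(1+\eps)\|L\|$.

Subnormal tuples have nontrivial invariant subspaces by a theorem of Yan \cite{Y}. Reflexivity has been established for certain subnormal tuples by McCarthy \cite{M}, for commuting isometries by Bercovici \cite{B94}, and for spherical isometries by Didas \cite{Di}. Eschmeier \cite{E} proved it for subnormal tuples with an isometric weak$^*$ continuous $H^\infty$-functional calculus on the unit ball; see \cite{DE} for strictly pseudoconvex and bounded symmetric domains. Prunaru \cite{P} obtained property $\mathbb A_1(1)$ for multiplier algebras of Bergman-type reproducing kernel spaces. To the best of our knowledge, the general problem has remained open (for its first part, see \cite{M,E,Di}).

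\begin{question}\label{Q}
Is every subnormal $d$-tuple $S$ reflexive? Is $\A_S$ even hyperreflexive, and does it have property $\mathbb A_1(1)$?
\end{question}

\begin{remark}
For $d=1$, reflexivity is the theorem of \cite{OT}, and property $\mathbb A_1(1)$ is due to Bercovici and Conway \cite{BC}. Hyperreflexivity is known for normal operators \cite{R}, for the unilateral shift \cite{Da}, for quasinormal operators \cite{KP}, and for operators with strong factorization properties, such as the Bergman shift \cite{B98}. We know of no earlier proof for an arbitrary subnormal operator.
\end{remark}

Our approach has some resemblance to the method by which Amritha, Bera, Chavan and Sequeira test quotient modules for subnormality (see \cite[proofs of Propositions 2.3 and 4.1]{ABCS}). They pass to the scalar representing measure of a single vector. If a suitable norm inequality is an equality at that vector, then the measure is forced onto a specified set, such as the torus, and this controls the action of all polynomials on the vector. Our argument runs in the opposite direction. We specify a measure first and attach to it an inequality, \eqref{Phi-positive} below. A vector at which this inequality is nearly an equality has a representing measure that nearly reproduces the specified one on the algebra. A variational principle then turns this approximate information into an exact estimate.

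\section{Statements of the main results}\label{S2}

The first part of Question~\ref{Q} has an affirmative answer in every dimension.

\begin{theorem}\label{thm-reflexive}
Let $S$ be a subnormal $d$-tuple on $\cH$. For $T\in\mathcal B(\cH)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $T$ leaves every submodule of $\cH$ invariant,
\item[(ii)] $T$ lies in the weak operator closure of the polynomials in $S$,
\item[(iii)] $T\in\A_S$.
\end{enumerate}
In particular, $S$ is reflexive.
\end{theorem}

Theorem~\ref{thm-reflexive} is deduced from a distance estimate, in which the number of generators plays no role.

\begin{theorem}\label{thm-hyper}
Let $\A$ be a subnormal algebra on $\cH$, and let $\mathscr S$ be a weak$^*$ closed linear subspace of $\A$. Then
\[
\dist(T,\mathscr S)\le10^{10}\,\beta_{\mathscr S}(T),\qquad T\in\mathcal B(\cH).
\]
\end{theorem}

We have not tried to optimize the constant. Neither theorem extends to arbitrary quotients of subnormal modules (see Example~\ref{ex-quotient}). The next result answers the remaining part of Question~\ref{Q}.

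\begin{theorem}\label{thm-factor}
Every subnormal algebra has property $\mathbb A_1(1)$.
\end{theorem}

The main tool is a statement about subspaces of $L^2$, with no algebra in it.

\begin{proposition}\label{prop-dom}
Let $m$ be a probability measure, let $\cM$ be a closed subspace of $L^2(m)$ containing $1$, and let $\nu\ll m$ be a probability measure.
\begin{enumerate}
\item[(i)] There is a unit vector $h\in\cM$ such that $h\ne0$ $\nu$-almost everywhere and
\begin{equation}\label{dom}
\int\Big|\frac uh\Big|\D\nu\le3\|u\|_{L^2(m)},\qquad u\in\cM.
\end{equation}
\item[(ii)] For each $\eps>0$ there is $\delta\in(0,1)$, depending only on $\eps$, such that if $\nu\ge(1-\delta)m$, then $h$ can be chosen with $\|h-1\|_{L^2(m)}\le\eps$.
\end{enumerate}
\end{proposition}

The vector $h$ nearly maximizes a geometric mean. Maximizing a weighted product is also the idea behind Ortega-Moreno's proof \cite{OM} of Ball's complex plank theorem \cite{Ba}. Here a maximizer need not exist, and we use the variational principle of Borwein and Preiss \cite{BP} instead. Several other devices are borrowed. Cauchy transforms are used in the manner of Thomson \cite{T}. Successive correction of rank-one functionals goes back to \cite{Br,OT} (see also \cite{B94}). Deriving distance estimates from factorization is the theme of \cite{B98}, and the passage from an algebra to its subspaces is due to Kraus and Larson \cite{KL}.

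Section~\ref{S3} sets up a function model, splits off the selfadjoint part of the algebra, and introduces the extremal problem. Section~\ref{S4} proves Proposition~\ref{prop-dom} and then Theorems~\ref{thm-factor}, \ref{thm-hyper} and \ref{thm-reflexive}, in that order. Section~\ref{S5} contains examples and two problems. The appendix proves the form of the variational principle that we need. Table~\ref{Table1} places the results among the earlier ones.

\begin{table}[htbp]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
Class & Reflexive & Hyperreflexive\\
\hline
normal operators & \cite{Sa} & \cite{R}\\
the unilateral shift & \cite{Sa} & \cite{Da}\\
subnormal operators & \cite{OT} & Theorem~\ref{thm-hyper}\\
commuting isometries & \cite{B94} & Theorem~\ref{thm-hyper}\\
spherical isometries & \cite{Di} & Theorem~\ref{thm-hyper}\\
all subnormal $d$-tuples & Theorem~\ref{thm-reflexive} & Theorem~\ref{thm-hyper}\\
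\hline
\end{tabular}
\vskip.15cm
\caption{Sources covering each class in full}\label{Table1}
\end{table}

\section{Preparatory results}\label{S3}

Fix a subnormal algebra $\A$ on $\cH$ and a commuting normal extension, on $\cK$, of a generating family. By Fuglede's theorem, the normal operators generate an abelian von Neumann algebra. We replace $\cK$ by the smallest reducing subspace containing $\cH$, and identify the von Neumann algebra with $L^\infty(\mu)$ for a probability measure $\mu$. Then no nonzero element of $L^\infty(\mu)$ annihilates $\cH$. Let $A\subseteq L^\infty(\mu)$ be the weak$^*$ closed unital algebra generated by the normal operators. It leaves $\cH$ invariant and generates $L^\infty(\mu)$ as a von Neumann algebra.

For $x,y\in\cK$, define $x\cdot y\in L^1(\mu)$ and $|x|\in L^2(\mu)$ by
\[
\inp{fx}{y}=\int f\,(x\cdot y)\D\mu\quad(f\in L^\infty(\mu)),\qquad |x|:=(x\cdot x)^{1/2}.
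\]
This product is sesquilinear and positive, so $|x\cdot y|\le|x||y|$ almost everywhere. Moreover, $(fx)\cdot(gy)=f\overline g\,(x\cdot y)$ for $f,g\in L^\infty(\mu)$. The \emph{representing measure} of $x$ is $\mu_x:=|x|^2\mu$. We call $x$ \emph{separating} if $|x|>0$ almost everywhere.

\begin{lemma}\label{lem-model}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] $\cH$ contains a separating vector. If $x$ is separating and $y\in\cH$, then $y+\lambda x$ is separating for almost every $\lambda\in\mathbb C$.
\item[(ii)] The map $f\mapsto f|_\cH$ is an isometry and a weak$^*$ homeomorphism of $A$ onto $\A$.
\item[(iii)] For $x\in\cH$, the map $fx\mapsto f$ extends to a unitary $A$-module map $h\mapsto\tilde h$ from $[x]$ onto the closure of $A$ in $L^2(\mu_x)$, and $|h|=|\tilde h||x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\{e_n\}$ be an orthonormal basis of $\cH$, and put $x_\lambda=\sum_n\lambda^ne_n$ for $|\lambda|<1/2$. At almost every point, $\sum_n2^{-n}|e_n|$ is finite and some $|e_j|$ is positive. At such a point, $x_\lambda\cdot e_j=\sum_n\lambda^n(e_n\cdot e_j)$ is a nonzero holomorphic function of $\lambda$. By Fubini's theorem, $x_\lambda$ is separating for almost every $\lambda$. The second assertion follows in the same way from $(y+\lambda x)\cdot x=y\cdot x+\lambda|x|^2$.

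(ii) If $x\in\cH$ is separating, then
\[
\|f\|_\infty\ge\|f|_\cH\|\ge\lim_{n\to\infty}\|f^nx\|^{1/n}=\|f\|_\infty .
\]
So restriction is a weak$^*$ continuous isometric homomorphism. By the Krein--\v Smulian theorem, it is a weak$^*$ homeomorphism onto a weak$^*$ closed algebra, which must be $\A$.

(iii) This follows from $|fx|=|f||x|$ by passing to limits.
\end{proof}

From now on we identify $A$ with $\A$. Thus $\A_*=L^1(\mu)/\A_\perp$ isometrically, where $\A_\perp$ is the annihilator of $\A$ in $L^1(\mu)$. Put
\[
\cZ:=\{k\in L^1(\mu): ak\in\A_\perp\text{ for some }a\in\A\text{ with }a\ne0\text{ a.e.}\}.
\]
We say that $\A$ is \emph{pure} if $\cZ$ is dense in $L^1(\mu)$.

\begin{lemma}\label{lem-split}
There is a projection $e\in\A$ such that $e\A=eL^\infty(\mu)$ and, if $e\ne1$, the subnormal algebra $(1-e)\A$ on $(1-e)\cH$ is pure.
\end{lemma}

\begin{proof}
Since $\A_\perp$ is an $\A$-module, $\cZ$ is a linear space containing $\A_\perp$. Its annihilator $\cZ^\perp$ in $L^\infty(\mu)$ is therefore contained in $\A$.

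Let $\psi\in\cZ^\perp$, $k\in\cZ$ and $f\in\A$. The function $1/|\lambda|$ is locally integrable in the plane. Hence, for almost every $\lambda\in\mathbb C$, we have $f-\lambda\ne0$ a.e.\ and $k/(f-\lambda)\in L^1(\mu)$. For these $\lambda$, the function $k/(f-\lambda)$ belongs to $\cZ$, as one sees on replacing $a$ by $a(f-\lambda)$. Therefore
\[
\int\frac{\psi k}{f-\lambda}\D\mu=0\quad\text{for almost every }\lambda\in\mathbb C.
\]
A compactly supported measure in the plane whose Cauchy transform vanishes almost everywhere is zero (see \cite[Section II.8]{G}). So the push-forward of $\psi k\mu$ under $f$ is zero, and in particular $\int f\psi k\D\mu=\int\overline f\psi k\D\mu=0$.

Thus the weak$^*$ closed space $\cZ^\perp$ is invariant under multiplication by $f$ and $\overline f$ for every $f\in\A$. It is therefore a weak$^*$ closed ideal of $L^\infty(\mu)$, say $\cZ^\perp=eL^\infty(\mu)$ with $e$ a projection. It follows that $eL^\infty(\mu)\subseteq\A$ and that $\cZ$ is a dense subspace of $(1-e)L^1(\mu)$. This gives both assertions.
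\end{proof}

The first summand is covered by standard facts (cf.\ \cite{R}), whose proofs we recall.

\begin{lemma}\label{lem-normal}
If $\A=L^\infty(\mu)$, then $\A$ has property $\mathbb A_1(1)$, and $\dist(T,\A)\le4\beta_\A(T)$ for all $T\in\mathcal B(\cH)$.
\end{lemma}

\begin{proof}
For a separating vector $x$, Lemma~\ref{lem-model}(iii) identifies $[x]$ with $L^2(\mu_x)$. Every $L\in\A_*$ is given by some $k\in L^1(\mu_x)$ of norm $\|L\|$, and $k=u\overline v$ with $|u|=|v|=|k|^{1/2}$. This proves the first assertion.

The commutant $\A'$ is a type I von Neumann algebra on a separable space. So it is generated by an increasing sequence of finite-dimensional unital $*$-algebras $F_n$. Each projection $P\in\A'$ satisfies $\|TP-PT\|\le\beta_\A(T)$. A selfadjoint contraction in $F_n$ is a convex combination of operators $2P-I$, and hence $\|UTU^*-T\|\le4\beta_\A(T)$ for every unitary $U\in F_n$. Average $UTU^*$ over the unitary group of $F_n$, and take a weak$^*$ cluster point as $n\to\infty$. This point lies in $\A''=\A$ and is within $4\beta_\A(T)$ of $T$.
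\end{proof}

We now introduce the extremal problem. Let $m$ be a probability measure and $\cM$ a closed subspace of $L^2(m)$ containing $1$. For a probability measure $\sigma$ with $\sigma\le Cm$ for some constant $C$, define
\[
c_\sigma:=\sup_{u\in\cM,\ \|u\|=1}\int\log|u|^2\D\sigma,\qquad
\Phi_\sigma(u):=\|u\|^2-1+c_\sigma-\int\log|u|^2\D\sigma,
\]
where $u\in\cM$. Taking $u=1$ gives $c_\sigma\ge0$, and Jensen's inequality gives $c_\sigma\le\log C$. In particular, $c_m=0$ and $\Phi_m(1)=0$.

\begin{lemma}\label{lem-Phi}
The function $\Phi_\sigma$ is lower semicontinuous on $\cM$, its infimum over the unit sphere is $0$, and
\begin{equation}\label{Phi-positive}
0\le\Phi_\sigma(u)\le\infty,\qquad u\in\cM.
\end{equation}
Moreover, for $u,v\in\cM$,
\begin{equation}\label{Phi-mean}
\int_{\mathbb T}\Phi_\sigma(u+\zeta v)\D\zeta=\|u\|^2+\|v\|^2-1+c_\sigma-2\int\log\max\{|u|,|v|\}\D\sigma.
\end{equation}
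\end{lemma}

\begin{proof}
The function $u\mapsto\int\log|u|\D\sigma$ is the decreasing limit of the continuous functions $u\mapsto\int\log\max\{|u|,1/n\}\D\sigma$. This gives the semicontinuity. The assertion about the infimum is the definition of $c_\sigma$. By homogeneity, $\Phi_\sigma(u)\ge\|u\|^2-1-\log\|u\|^2\ge0$. Finally, \eqref{Phi-mean} follows from Jensen's formula
\[
\int_{\mathbb T}\log|a+\zeta b|\D\zeta=\log\max\{|a|,|b|\},\qquad a,b\in\mathbb C.
\]
The order of integration may be changed because $\log|u+\zeta v|\le|u|+|v|\in L^1(\sigma)$.
\end{proof}

Near equality in \eqref{Phi-positive} already yields approximate factorization with the best constant.

\begin{lemma}\label{lem-approx}
Let $L\in\A_*$ with $\|L\|=1$, and let $0<\eps\le1/4$. There are $x,y$ in the closed unit ball of $\cH$ such that $\|L-x\otimes y\|\le6\eps$.
\end{lemma}

\begin{proof}
Fix a separating unit vector $x_0\in\cH$. Let $m=\mu_{x_0}$, and let $\cM$ be the closure of $\A$ in $L^2(m)$. By weak$^*$ compactness, there is $f\in\A$ with $\|f\|=L(f)=1$. Choose $k_n\in L^1(\mu)$ representing $L$ with $\|k_n\|_1\to1$. Then $\int(|k_n|-\re fk_n)\D\mu\to0$. We have the pointwise inequalities
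\[
\big||k_n|-fk_n\big|^2\le2|k_n|\,(|k_n|-\re fk_n),\qquad(1-|f|)|k_n|\le|k_n|-\re fk_n.
\]
Put $E=\{|f|\ge1-\eps^2\}$. The first inequality and the Cauchy--Schwarz inequality give $\||k_n|-fk_n\|_1\to0$. The second gives $\int_{E^c}|k_n|\D\mu\to0$. Hence $\|k_n-1_E|k_n|/f\|_1\to0$ and $\int_E|k_n|\D\mu\to1$. Take $n$ large and then $N$ large, and normalize the measure $1_E\min\{|k_n|,N|x_0|^2\}\mu$. This produces a probability measure $\sigma$, carried by $E$ and bounded by a multiple of $m$, such that
\begin{equation}\label{L-sigma}
\Big|L(g)-\int\frac gf\D\sigma\Big|\le\eps\|g\|,\qquad g\in\A.
\end{equation}

Choose a unit vector $h\in\cM$ with $\Phi_\sigma(h)\le\eps^2$, and let $g\in\A$ with $\|g\|\le1$. Since $\log|1+a|\ge\re a-|a|^2$ for $|a|\le1/2$, on $E$ we have
\[
\log|f+\eps g|=\log|f|+\log|1+\eps g/f|\ge\eps\re(g/f)-4\eps^2.
\]
Also, $\|(f+\eps g)h\|^2\le1+2\eps\re\inp{gh}{fh}+\eps^2$. By \eqref{Phi-positive},
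\begin{align*}
0\le\Phi_\sigma((f+\eps g)h)&=\Phi_\sigma(h)+\|(f+\eps g)h\|^2-1-2\int\log|f+\eps g|\D\sigma\\
&\le10\eps^2+2\eps\re\Big(\inp{gh}{fh}-\int\frac gf\D\sigma\Big).
\end{align*}
Multiplying $g$ by unimodular constants, we get $|\inp{gh}{fh}-\int(g/f)\D\sigma|\le5\eps$. Let $x\in[x_0]$ correspond to $h$ under Lemma~\ref{lem-model}(iii), and put $y=fx$. The conclusion follows from \eqref{L-sigma}.
\end{proof}

\section{Proofs of the main results}\label{S4}

\begin{proof}[Proof of Proposition~\ref{prop-dom}]
We prove both parts together, taking $\eps=1$ for (i). Fix $\delta>0$ with $13\delta^{1/4}\le\min\{\eps/2,1/20\}$.

Let $w=\mathrm d\nu/\mathrm dm$. Choose $0<N_0<N_1<\cdots$ tending to infinity such that
\[
\int\max\{w-N_j,0\}\D m\le2^{-j}\delta,\qquad j\ge0.
\]
If $\nu\ge(1-\delta)m$, take $N_0=1-\delta$. Write $w$ as the sum of $\min\{w,N_0\}$ and the functions $\min\{w,N_j\}-\min\{w,N_{j-1}\}$, $j\ge1$, and omit the terms that vanish. This gives
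\[
\nu=\sum_jp_j\sigma_j,\qquad\sum_jp_j=1,\qquad p_0\ge1-\delta,\qquad0<p_j\le2^{1-j}\delta\quad(j\ge1),
\]
where each $\sigma_j$ is a probability measure bounded by a multiple of $m$. Note that $\sum_{j\ge1}\sqrt{p_j}\le4\sqrt\delta$. By Lemma~\ref{lem-Phi}, the function
\[
\Phi:=\sum_jp_j\Phi_{\sigma_j}:\cM\to[0,\infty]
\]
is lower semicontinuous. Choose unit vectors $h_j\in\cM$ with $\Phi_{\sigma_j}(h_j)\le\delta$. If $\nu\ge(1-\delta)m$, then $\sigma_0=m$, and we take $h_0=1$.

We first find a point near $h_0$ at which $\Phi$ is small. For a sequence $\zeta=(\zeta_j)$ in $\mathbb T$, let $g_\zeta=\sum_j\zeta_j\sqrt{p_j}\,h_j$. The series converges absolutely, and the average of $\|g_\zeta\|^2$ is $1$. Apply \eqref{Phi-mean} in the variable $\zeta_j$, bound the maximum there from below by $\sqrt{p_j}|h_j|$, and then integrate in the other variables. The result is
\[
\int\Phi_{\sigma_j}(g_\zeta)\D\zeta\le\Phi_{\sigma_j}(h_j)+\log\frac1{p_j}\le\delta+\log\frac1{p_j}.
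\]
Since $t\log(1/t)\le\min\{1-t,\sqrt t\}$ for $0<t\le1$, we obtain
\[
\int\Phi(g_\zeta)\D\zeta\le2\delta+4\sqrt\delta\le6\sqrt\delta.
\]
So $\Phi(g)\le6\sqrt\delta$ for some $g=g_\zeta$. As $\Phi$ is invariant under multiplication by unimodular constants, we may assume that $\zeta_0=1$. Then $\|g-h_0\|\le5\sqrt\delta$.

By Lemma~A of the appendix, there is $h\in\cM$ with $\Phi(h)<\infty$ such that
\[
\|h-h_0\|\le5\sqrt\delta+3(6\sqrt\delta)^{1/2}\le13\delta^{1/4}
\]
and
\begin{equation}\label{submean}
\Phi(h)\le\|u\|^2+\int_{\mathbb T}\Phi(h+\zeta u)\D\zeta,\qquad u\in\cM.
\end{equation}
Since $\Phi(h)$ is finite, $\log|h|\in L^1(\sigma_j)$ for every $j$. In particular, $h\ne0$ $\nu$-almost everywhere. By \eqref{Phi-mean},
\[
\int_{\mathbb T}\Phi_{\sigma_j}(h+\zeta u)\D\zeta+2\int\log^+\Big|\frac uh\Big|\D\sigma_j=\Phi_{\sigma_j}(h)+\|u\|^2.
\]
All terms here are nonnegative. Multiply by $p_j$, sum over $j$, and use \eqref{submean} to get
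\begin{equation}\label{log-dom}
\int\log^+\Big|\frac uh\Big|\D\nu\le\|u\|^2,\qquad u\in\cM.
\end{equation}

For $t\ge0$ and $a>0$, direct integration gives
\[
\max\{t,a\}=a+a\log^+\frac ta+\int_a^\infty\log^+\frac ts\D s.
\]
Put $t=|u/h|$, integrate against $\nu$, and apply \eqref{log-dom} to $u/a$ and $u/s$. This yields $\int|u/h|\D\nu\le a+2\|u\|^2/a$. Minimizing over $a$, we get $\int|u/h|\D\nu\le2\sqrt2\,\|u\|$.

Finally, $\|h\|\le21/20$ and $2\sqrt2\cdot21/20<3$. So the unit vector $h/\|h\|$ satisfies \eqref{dom}, and its distance from $h_0$ is at most $2\|h-h_0\|\le\eps$.
\end{proof}

\begin{remark}\label{rmk-dom}
Let $x\in\cH$ be a separating unit vector, and let $w\in L^1(\mu)$ be a probability density. Apply Proposition~\ref{prop-dom} with $m=\mu_x$ and $\nu=w\mu$ to the closure of $\A$ in $L^2(m)$. By Lemma~\ref{lem-model}(iii), there is a unit vector $h\in[x]$ such that
\begin{equation}\label{dom-module}
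\int|f|\,w\D\mu\le3\|fh\|,\qquad f\in\A.
\end{equation}
If $w\ge(1-\delta)|x|^2$, with $\eps$ and $\delta$ as in Proposition~\ref{prop-dom}(ii), then $h$ can be chosen separating and with $\|h-x\|\le\eps$.
\end{remark}

For a pure algebra, the subspace $[x]$ in Remark~\ref{rmk-dom} can be taken almost orthogonal to any given finite set.

\begin{lemma}\label{lem-deep}
Let $\A$ be pure, $y_1,\dots,y_n\in\cH$ and $\tau>0$. There is a separating unit vector $x\in\cH$ such that $\sum_i\|P_{[x]}y_i\|\le\tau$.
\end{lemma}

\begin{proof}
We claim that, for every separating $x_0\in\cH$ and every $y\in\cH$, there is a separating $x_1\in[x_0]$ with
\begin{equation}\label{shrink}
\|P_{[x_1]}y\|^2\le0.91\,\|P_{[x_0]}y\|^2.
\end{equation}
Since $[x_1]\subseteq[x_0]$, the lemma follows by applying the claim sufficiently many times to each of $y_1,\dots,y_n$ in turn.

To prove the claim, we may assume that $y$ is a unit vector in $[x_0]$. By Lemma~\ref{lem-model}(i), there is a separating unit vector $x\in[x_0]$ with $\|x-y\|\le0.01$. Let $\delta\le0.01$ correspond to $\eps=0.01$ in Proposition~\ref{prop-dom}(ii). By purity, there are $k\in L^1(\mu)$ and $a\in\A$ such that
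\[
a\ne0\text{ a.e.},\qquad ak\in\A_\perp,\qquad t:=\big\|k-|x|^2\big\|_1\le\delta.
\]
The probability density $w=\big(|x|^2+\big|k-|x|^2\big|\big)/(1+t)$ satisfies $w\ge(1-\delta)|x|^2$ and $|k|\le1.01\,w$. Remark~\ref{rmk-dom} gives a separating $h\in[x]$ that satisfies \eqref{dom-module} and $\|h-x\|\le0.01$. For every $f\in\A$,
\[
0.99\le\Big|\int k\D\mu\Big|=\Big|\int(1-fa)k\D\mu\Big|\le3.03\,\|h-fah\|.
\]
So the separating vector $x_1=ah\in[x_0]$ satisfies $\dist(h,[x_1])\ge0.32$. Hence $\dist(y,[x_1])\ge0.3$, which is \eqref{shrink}.
\end{proof}

The next lemma improves an approximate factorization.

\begin{lemma}\label{lem-step}
Let $\A$ be pure. Let $x,y\in\cH$, $L\in\A_*$ and $r,s>0$, and suppose that $\|L-x\otimes y\|\le r$. Then there are $u,v\in\cH$ such that
\[
\|u\|\le s,\qquad\|v\|\le\frac{24r}s,\qquad\|u\|\,\|P_{[u]}y\|\le\frac r8,
\]
and $\|L-(x+u)\otimes(y+v)\|\le r/4$.
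\end{lemma}

\begin{proof}
Put $R=L-x\otimes y$. There is a probability density $w$ with $|R(f)|\le\frac43r\int|f|w\D\mu$ for all $f\in\A$. By Lemma~\ref{lem-deep}, there is a separating unit vector $x_0$ with $\|P_{[x_0]}y\|\le r/(8s)$. Choose a unit vector $h\in[x_0]$ satisfying \eqref{dom-module}. Then $|R(f)|\le4r\|fh\|$, so the Riesz representation theorem gives $g\in\cH$ with
\[
R=h\otimes g,\qquad\|g\|\le4r.
\]

For $\lambda\in\mathbb D$, let $x_\lambda=x+\lambda sh$ and
\[
G_\lambda=\Big\{|x_\lambda\cdot g|>\frac s6\,|h\cdot g|\Big\}.
\]
We have $x_\lambda\cdot g=x\cdot g+\lambda s\,(h\cdot g)$. So a point at which $h\cdot g\ne0$ lies outside $G_\lambda$ only when $\lambda$ belongs to a certain disc of radius $1/6$. Averaging over $\mathbb D$ with respect to normalized area, we find $\lambda\in\mathbb D$ such that
\[
\int_{G_\lambda^c}|h\cdot g|\D\mu\le\frac1{36}\|h\|\|g\|\le\frac r9.
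\]
Let $q=(h\cdot g)/(x_\lambda\cdot g)$ on $G_\lambda$ and $q=0$ elsewhere. Then $\|q\|_\infty\le6/s$. Put $u=\lambda sh$ and $v=P_\cH(\overline qg)$. Since $[u]\subseteq[x_0]$, the three displayed bounds in the statement hold. For $f\in\A$, we have $fx_\lambda\in\cH$, and therefore
\[
\inp{fx_\lambda}{v}=\inp{fx_\lambda}{\overline qg}=\int_{G_\lambda}f\,(h\cdot g)\D\mu.
\]
Thus $\|R-x_\lambda\otimes v\|\le r/9$. Also, $\|u\otimes y\|\le\|u\|\|P_{[u]}y\|\le r/8$. It remains to note that
\[
L-(x+u)\otimes(y+v)=(R-x_\lambda\otimes v)-u\otimes y.\qedhere
\]
\end{proof}

Under the hypotheses of Lemma~\ref{lem-step}, put $x_0=x$ and $y_0=y$, and apply the lemma repeatedly, with $4^{-n}r$ and $2^{-n-1}s$ in place of $r$ and $s$ at step $n\ge0$. We obtain $x_{n+1}=x_n+u_n$ and $y_{n+1}=y_n+v_n$ with
\begin{equation}\label{iteration}
\sum_n\|u_n\|\le s,\qquad\sum_n\|v_n\|\le\frac{96r}s,\qquad\sum_n\|u_n\|\,\|P_{[u_n]}y_n\|\le\frac r6.
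\end{equation}
The limits $x'=\lim x_n$ and $y'=\lim y_n$ satisfy
\begin{equation}\label{limit}
L=x'\otimes y',\qquad\|x'-x\|\le s,\qquad\|y'-y\|\le96r/s.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-factor}]
Suppose first that $\A$ is pure and $\|L\|=1$. Start from the vectors of Lemma~\ref{lem-approx}, and use \eqref{limit} with $r=6\eps$ and $s=\sqrt\eps$. Then $L=x'\otimes y'$ with
\[
\|x'\|\|y'\|\le(1+\sqrt\eps)(1+576\sqrt\eps).
\]
As $\eps$ is arbitrarily small, $\A$ has property $\mathbb A_1(1)$.

In general, let $e$ be as in Lemma~\ref{lem-split}, and let $L_1$ and $L_2$ be the restrictions of $L$ to $e\A$ and $(1-e)\A$. Then $\|L\|=\|L_1\|+\|L_2\|$. By Lemma~\ref{lem-normal} and the pure case, $L_i=x_i\otimes y_i$, where $x_1,y_1\in e\cH$, $x_2,y_2\in(1-e)\cH$, and $\|x_i\|^2,\|y_i\|^2\le(1+\eps)\|L_i\|$. The vectors $x_1+x_2$ and $y_1+y_2$ give the required factorization.
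\end{proof}

Theorem~\ref{thm-factor} implies that, for every weak$^*$ closed subspace $\mathscr S$ of a subnormal algebra $\A$,
\begin{equation}\label{relative}
\dist(f,\mathscr S)=\beta_{\mathscr S}(f),\qquad f\in\A.
\end{equation}
Indeed, $\dist(f,\mathscr S)$ is the supremum of $|L(f)|$ over those $L$ in the unit ball of $\A_*$ that vanish on $\mathscr S$. If such an $L$ equals $x\otimes y$, then $y\perp\mathscr Sx$, and so $|L(f)|\le\beta_{\mathscr S}(f)\|x\|\|y\|$.

We turn to operators outside $\A$. The definition of $\beta_\A(T)$ gives no bound on the elements of $\A$ that approximate $T$ at a given vector. The following lemma supplies one.

\begin{lemma}\label{lem-local}
Let $\A$ be pure, let $T\in\mathcal B(\cH)$ with $\|T\|\le1$, and put $\beta=\beta_\A(T)$. For every $x\in\cH$ there is $f\in\A$ such that
\[
\|f\|\le500,\qquad\|(T-f)x\|\le3\beta\|x\|.
\]
\end{lemma}

\begin{proof}
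We may assume that $\|x\|=1$. The set
\[
\{fx+z:f\in\A,\ \|f\|\le500,\ z\in\cH,\ \|z\|\le3\beta\}
\]
is convex and weakly compact. By the Hahn--Banach theorem, it contains $Tx$ provided that
\begin{equation}\label{support}
|\inp{Tx}{y}|\le3\beta\|y\|+500\,\|x\otimes y\|,\qquad y\in\cH.
\end{equation}
To prove \eqref{support}, let $r>\|x\otimes y\|$, and construct the sequences in \eqref{iteration} with $L=0$ and $s=1$. Then $\|x_n\|\le2$ and $\|y_n\|\le M:=\|y\|+96r$ for all $n$. By \eqref{limit}, $y'\perp[x']$, and hence $|\inp{Tx'}{y'}|\le2\beta M$. Furthermore,
\begin{align*}
|\inp{Tx_{n+1}}{y_{n+1}}-\inp{Tx_n}{y_n}|&\le|\inp{Tu_n}{y_n}|+|\inp{Tx_{n+1}}{v_n}|\\
&\le\beta M\|u_n\|+\|u_n\|\,\|P_{[u_n]}y_n\|+2\|v_n\|,
\end{align*}
because $\|P^\perp_{[u_n]}Tu_n\|\le\beta\|u_n\|$. Sum over $n$, and use \eqref{iteration} and $\beta\le1$, to obtain
\[
|\inp{Tx}{y}|\le3\beta M+\frac r6+192r\le3\beta\|y\|+500r.
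\]
Letting $r$ decrease to $\|x\otimes y\|$ proves \eqref{support}.
\end{proof}

We next show that an element of $\A$ which approximates $T$ at one well-chosen vector also approximates it, in the weak sense, on a prescribed finite family of vectors.

\begin{proposition}\label{prop-pure}
If $\A$ is pure, then $\dist(T,\A)\le10^9\beta_\A(T)$ for every $T\in\mathcal B(\cH)$.
\end{proposition}

\begin{proof}
Let $T\notin\A$. Since $\A$ is weak$^*$ closed, the distance from $T$ to $\A$ is attained. After subtracting an element of $\A$ and rescaling, we may assume that $\|T\|=\dist(T,\A)=1$. Put $\beta=\beta_\A(T)$, fix $t\in(0,1]$, and set $\kappa=6\beta+501t$. We shall prove that
\begin{equation}\label{goal}
1\le\frac{8\beta}t+\sqrt{12000\,\kappa}.
\end{equation}
For $t=10^{-7}$ and $\beta\le10^{-9}$, the right side is less than $0.08+0.78$. So \eqref{goal} forces $\beta>10^{-9}$, as required.

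Let $x_1,\dots,x_n,y_1,\dots,y_n\in\cH$ satisfy $\sum\|x_i\|^2\le1$ and $\sum\|y_i\|^2\le1$, and let $\tau>0$. Choose a probability density
\[
w\ge\frac12\sum_{i=1}^n\big(|x_i|^2+|y_i|^2\big).
\]
By Lemma~\ref{lem-deep} and Remark~\ref{rmk-dom}, there is a unit vector $h$ satisfying \eqref{dom-module} such that the projection $P=P_{[h]}$ satisfies $\sum\|Py_i\|\le\tau$. By Lemma~\ref{lem-local}, there is $f\in\A$ with $\|f\|\le500$ and $\|(T-f)h\|\le3\beta$.

Fix $\zeta\in\mathbb T^n$, and write $X=\sum\zeta_ix_i$, $Y=\sum\zeta_iy_i$ and $\rho=1+\|X\|$. Lemma~\ref{lem-local} also gives $g\in\A$, depending on $\zeta$, with
\begin{equation}\label{g-choice}
\|g\|\le500,\qquad\|(T-g)(h+tX)\|\le3\beta\rho.
\end{equation}
We draw two conclusions from \eqref{g-choice}. First, $\|P^\perp(T-g)h\|=\|P^\perp Th\|\le\beta$, so that $\|P^\perp(T-g)X\|\le4\beta\rho/t$. Since $\|PY\|\le\tau$, this gives
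\begin{equation}\label{first}
|\inp{(T-g)X}{Y}|\le\frac{4\beta}t\,\rho\|Y\|+501\tau\|X\|.
\end{equation}
Second,
\[
\|(g-f)h\|\le\|(T-f)h\|+\|(T-g)h\|\le3\beta+3\beta\rho+501t\|X\|\le\kappa\rho.
\]
As $\|g-f\|\le1000$, inequality \eqref{dom-module} yields $\int|g-f|^2w\D\mu\le3000\kappa\rho$. The function $X\cdot Y$ vanishes where $w$ does. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{second}
|\inp{(g-f)X}{Y}|\le\sqrt{3000\,\kappa\rho J},\qquad J:=\int_{\{w>0\}}\frac{|X\cdot Y|^2}{w}\D\mu.
\end{equation}
Adding \eqref{first} and \eqref{second} gives a bound for $|\inp{(T-f)X}{Y}|$ in which $g$ no longer appears.

We average this bound over $\zeta\in\mathbb T^n$. The averages of $\|X\|^2$ and $\|Y\|^2$ are at most $1$, so those of $\rho$ and $\rho\|Y\|$ are at most $2$. The characters $\zeta_i\overline{\zeta_j}$ with $i\ne j$ are distinct and nontrivial. Therefore, almost everywhere,
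\begin{align*}
\int_{\mathbb T^n}|X\cdot Y|^2\D\zeta&=\Big|\sum_ix_i\cdot y_i\Big|^2+\sum_{i\ne j}|x_i\cdot y_j|^2\\
&\le2\Big(\sum_i|x_i|^2\Big)\Big(\sum_j|y_j|^2\Big)\le2w^2.
\end{align*}
So the average of $J$ is at most $2$. Since $f$ does not depend on $\zeta$, we conclude that
\begin{equation}\label{finite}
\Big|\sum_{i=1}^n\inp{(T-f)x_i}{y_i}\Big|\le\frac{8\beta}t+501\tau+\sqrt{12000\,\kappa}.
\end{equation}

By trace class duality, $\dist(T,\A)$ is the supremum of $|\sum_{i\ge1}\inp{Tx_i}{y_i}|$ over all sequences with $\sum\|x_i\|^2\le1$, $\sum\|y_i\|^2\le1$ and $\sum x_i\otimes y_i=0$ in $\A_*$. Given such sequences, apply \eqref{finite} to their first $n$ terms. The infinite sum is unchanged when $T$ is replaced by $T-f$, and $\|T-f\|\le501$. Hence
\[
\Big|\sum_{i\ge1}\inp{Tx_i}{y_i}\Big|\le\frac{8\beta}t+501\tau+\sqrt{12000\,\kappa}+501\sum_{i>n}\|x_i\|\|y_i\|.
\]
Letting $\tau\to0$ and $n\to\infty$ proves \eqref{goal}.
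\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hyper}]
Put $\beta=\beta_{\mathscr S}(T)$, so that $\beta_\A(T)\le\beta$. Let $e$ be as in Lemma~\ref{lem-split}. Both $e\cH$ and $(1-e)\cH$ are invariant under $\A$. Hence
\[
\|eT(1-e)+(1-e)Te\|\le\beta.
\]
The compressions $T_1$ and $T_2$ of $T$ to these two subspaces satisfy $\beta_{e\A}(T_1)\le\beta$ and $\beta_{(1-e)\A}(T_2)\le\beta$. By Lemma~\ref{lem-normal} and Proposition~\ref{prop-pure}, there is $f\in\A$ with $\|T-f\|\le C\beta$, where $C=10^9+1$. By \eqref{relative},
\[
\dist(f,\mathscr S)=\beta_{\mathscr S}(f)\le\beta+\|T-f\|\le(C+1)\beta.
\]
Thus $\dist(T,\mathscr S)\le(2C+1)\beta\le10^{10}\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-reflexive}]
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. If (i) holds, then $\beta_{\A_S}(T)=0$, and Theorem~\ref{thm-hyper} gives $T\in\A_S$.
\end{proof}

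Formula \eqref{relative} also shows that the norm of a quotient algebra can be read off from quotient modules. This consequence of property $\mathbb A_1(1)$ was used for Nevanlinna--Pick interpolation by Davidson and Hamilton \cite{DH}.

\begin{corollary}
Let $\mathscr I$ be a weak$^*$ closed ideal in a subnormal algebra $\A$, and put $\mathcal Q_x=[x]\ominus\overline{\mathscr Ix}$. Then
\[
\dist(f,\mathscr I)=\sup_{x\in\cH}\big\|P_{\mathcal Q_x}f|_{\mathcal Q_x}\big\|,\qquad f\in\A.
\]
\end{corollary}

\begin{proof}
Every element of $\mathscr I$ has zero compression to $\mathcal Q_x$, so the supremum is at most $\dist(f,\mathscr I)$. Since $\overline{\mathscr Ix}$ is invariant under $f$, we have $\dist(fx,\mathscr Ix)=\|P_{\mathcal Q_x}fP_{\mathcal Q_x}x\|$. The reverse inequality now follows from \eqref{relative}.
\end{proof}

\section{Examples and limits of the main results}\label{S5}

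For cyclic modules, Theorem~\ref{thm-reflexive} contains a criterion for polynomial approximation.

\begin{example}
Let $\mu$ be any compactly supported probability measure on $\mathbb C^d$. Write $P^2(\mu)$ for the closure of the polynomials in $L^2(\mu)$, and $P^\infty(\mu)$ for their weak$^*$ closure in $L^\infty(\mu)$. Then, for $\varphi\in L^\infty(\mu)$,
\[
\varphi\in P^\infty(\mu)\quad\Longleftrightarrow\quad\varphi\in P^2(|h|^2\mu)\ \text{ for every }h\in P^2(\mu).
\]
Indeed, the condition on the right says that multiplication by $\varphi$ preserves every cyclic submodule of $P^2(\mu)$. By Theorem~\ref{thm-reflexive} and Lemma~\ref{lem-model}(ii), this holds exactly when it agrees on $P^2(\mu)$ with multiplication by some $\psi\in P^\infty(\mu)$. Evaluating at $1$ gives $\varphi=\psi$.
\end{example}

A repeated factor in a homogeneous polynomial prevents the corresponding quotient module from being subnormal (see \cite[Proposition 2.3]{ABCS}). The simplest such quotient is not reflexive either, and nearby quotients have large distance constants.

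\begin{example}\label{ex-quotient}
For $0\le a<1$, consider the quotient of the Hardy module $H^2(\mathbb D)$ by $z(z-a)H^2(\mathbb D)$. In the orthonormal basis $1,\ \sqrt{1-a^2}\,z/(1-az)$, multiplication by $z$ compresses to the first of the matrices
\[
S_a=\begin{pmatrix}0&0\\ \sqrt{1-a^2}&a\end{pmatrix},\qquad T=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
The nontrivial invariant subspaces of $S_a$ are the lines through $(0,1)$ and $(a,-\sqrt{1-a^2})$. Thus $\beta_{\A_{S_a}}(T)=a\sqrt{1-a^2}$. On the other hand, the distance from $T$ to $\A_{S_a}=\operatorname{span}\{I,S_a\}$ is continuous in $a$ and equals $1/2$ at $a=0$. So $S_0$ is not reflexive, and the distance constants of $\A_{S_a}$ are unbounded as $a\to0$.
\end{example}

Inequality \eqref{log-dom} places $u/h$ in weak $L^2(\nu)$. The last example shows that the $L^1$-norm in \eqref{dom} cannot be replaced by the $L^2$-norm, whatever the constant.

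\begin{example}
On $\mathbb C$, with area measure $\mathrm dA$, consider the probability measures
\[
\mathrm dm=\frac2\pi\,\frac{\mathrm dA}{(1+|z|^2)^3},\qquad\mathrm d\nu=\frac1\pi\,\frac{\mathrm dA}{(1+|z|^2)^2},
\]
and let $\cM=\operatorname{span}\{1,z\}\subseteq L^2(m)$. If $h\in\cM$ is nonconstant, then $1/h\notin L^2(\nu)$. If $h$ is a nonzero constant, then $z/h\notin L^2(\nu)$.
\end{example}

Two quantitative problems are left open by our arguments.
\begin{enumerate}
\item[$\bullet$] What is the best constant in Theorem~\ref{thm-hyper}, and is it the same for single operators as for arbitrary families?
\item[$\bullet$] What is the best constant in \eqref{dom}?
\end{enumerate}

\section*{Appendix: A variational principle with circular means}

The following is a special case of the principle of Borwein and Preiss \cite{BP}, averaged over circles. We include its short proof.

\begin{lemmaA}
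Let $\cM$ be a Hilbert space and $\Phi:\cM\to[0,\infty]$ a lower semicontinuous function. Suppose that $\Phi(g)\le\eta^2$ for some $g\in\cM$ and $\eta>0$. Then there is $h\in\cM$ such that $\|h-g\|\le3\eta$, $\Phi(h)<\infty$, and
\[
\Phi(h)\le\|u\|^2+\int_{\mathbb T}\Phi(h+\zeta u)\D\zeta,\qquad u\in\cM.
\]
\end{lemmaA}

\begin{proof}
Put $\Psi_0=\Phi$ and $g_0=g$. Suppose that $\Psi_n$ and $g_n$ have been chosen with $\Psi_n(g_n)\le\inf\Psi_n+8^{-n}\eta^2<\infty$. Define
\[
\Psi_{n+1}(v)=\Psi_n(v)+2^{-n-1}\|v-g_n\|^2.
\]
Since $\Psi_{n+1}(g_n)=\Psi_n(g_n)$, we can choose $g_{n+1}$ with
\[
\Psi_{n+1}(g_{n+1})\le\min\big\{\Psi_n(g_n),\ \inf\Psi_{n+1}+8^{-n-1}\eta^2\big\}.
\]
Then
\[
2^{-n-1}\|g_{n+1}-g_n\|^2=\Psi_{n+1}(g_{n+1})-\Psi_n(g_{n+1})\le\Psi_n(g_n)-\inf\Psi_n\le8^{-n}\eta^2.
\]
So $\|g_{n+1}-g_n\|\le\sqrt2\,2^{-n}\eta$, and $g_n$ converges to some $h$ with $\|h-g\|\le3\eta$.

Let $Q(v)=\sum_{n\ge0}2^{-n-1}\|v-g_n\|^2$, which is finite everywhere. The functions $\Psi_n$ increase to $\Psi:=\Phi+Q$. For each $k$, lower semicontinuity gives
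\[
\Psi_k(h)\le\liminf_{n\to\infty}\Psi_k(g_n)\le\liminf_{n\to\infty}\Psi_n(g_n)\le\inf\Psi.
\]
Hence $h$ minimizes $\Psi$, and $\Phi(h)\le\Psi(g)<\infty$. Now average the inequality $\Psi(h)\le\Psi(h+\zeta u)$ over $\zeta\in\mathbb T$, and use
\[
\int_{\mathbb T}Q(h+\zeta u)\D\zeta=Q(h)+\|u\|^2.\qedhere
\]
\end{proof}

\end{document}
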